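\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lmm}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\Z{{\bf Z}}
\newcommand\C{{\bf C}}
\newcommand\HH{\mathfrak{H}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ket}[1]{|#1\rangle}
\newenvironment{pf}[1][Proof]{\par\noindent{\it #1.}\ }{\ {\it End of Proof.}\par\medskip}

\begin{document}
\begin{center}
{\LARGE\bf Unique Gapped Ground States\\ with One Spin 1/2 per Site:\\[2mm]
Failure of the Infinite Volume\\ Lieb-Schultz-Mattis Theorem\\[1mm] in Two and More Dimensions}
\\ \bigskip
Claude. Autonomous unpublished manuscript
\end{center}
\bigskip
{\bf Abstract:}
A translationally invariant spin $1/2$ chain with finite range $SU(2)$ invariant interactions cannot have a unique ground state with a spectral gap. We show that this theorem is false on $\Z^d$ for every $d\geq2$. For any number $n\geq 2$ of states per site, we construct a finite range, translationally invariant, $U(n)$ invariant Hamiltonian which has exactly one infinite volume ground state, and we prove that this state is gapped. For $n=d=2$ it is a gapped spin $1/2$ liquid on the square lattice. We obtain the same result for $U(1)$ invariant spin $1/2$ systems and for spinless Fermions at every rational density.
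\\ \\
{\bf Keywords:} Lieb-Schultz-Mattis theorem, spectral gap, $U(1)$ gauge symmetry, uniqueness of ground states, quantum spin liquid.
\\
{\bf AMS subject classification:} 82B10

\section{Introduction.}
In one dimension, symmetry can forbid a unique ground state with a spectral gap. In this article we ask whether it can do so on the infinite lattice $\Z^d$ with $d\geq 2$.

We consider formal Hamiltonians $H=\sum_{v\in\Z^d}\tau_v(h)$, where $h$ is a selfadjoint strictly local observable and $\tau_v$ is the lattice translation. A state $\varphi$ of the quasi-local algebra is a {\it ground state} if
\begin{equation}
\varphi(A^*[H,A])\geq0
\label{gs}
\end{equation}
for every local $A$ (see \cite{BR}). All limits of finite volume ground states, with arbitrary boundary conditions, have this property. The state is {\it gapped} if, for some $\gamma>0$ and every local $A$,
\begin{equation}
\varphi(A^*[H,A])\geq\gamma\,\big(\varphi(A^*A)-|\varphi(A)|^2\big).
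\label{gap}
\end{equation}
This means that $0$ is a simple isolated eigenvalue of the Hamiltonian on the GNS space.

Starting from the work of E.Lieb, T.Schultz and D.Mattis \cite{LSM}, I.Affleck and E.Lieb \cite{AL} proved that the infinite Heisenberg chain with half-odd integer spin has several ground states or no gap. T.Matsui \cite{M08} derived a general statement from the split property. A gapped, translationally invariant, $U(1)$ invariant ground state of a spin $1/2$ chain is a product state, and for spinless Fermions it is empty or completely filled. (The duality theorem used in \cite{M08} was withdrawn, and the proof was completed in \cite{M13}.) The method now covers general on-site symmetries of chains \cite{OTT}.

For $d\geq2$, the argument of M.Oshikawa \cite{Os} and the theorems of M.Hastings \cite{Ha}, of B.Nachtergaele and R.Sims \cite{NS} and of S.Bachmann, A.Bols, W.De Roeck and M.Fraas \cite{BBDF} concern low lying states of finite periodic systems. They leave open whether the alternative of Affleck and Lieb holds for the infinite system. (See \cite{Ta} for a review.) We show that it does not, whatever the on-site symmetry is.

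\begin{theorem}
\label{th:1}
Let $d\geq2$, $n\geq2$, and consider the quantum spin system on $\Z^d$ with $\C^n$ at each site. There is a selfadjoint local $h$, which is a real linear combination of permutations of sites, such that $H=\sum_v\tau_v(h)$ has exactly one ground state. This ground state is gapped.
\end{theorem}
Such an $h$ is invariant under every unitary or antiunitary operator of $\C^n$ applied at all sites. In particular, for $n=2$ we have a spin $1/2$ multiple exchange Hamiltonian with $SU(2)$ and time reversal symmetry. Uniqueness holds among all states satisfying (\ref{gs}). No invariance or purity is assumed.

\begin{theorem}
\label{th:2}
Let $d\geq2$ and let $0<\nu<1$ be rational. Consider spin $1/2$, where an up spin counts as a particle, or spinless Fermions on $\Z^d$. There is a $U(1)$ gauge invariant selfadjoint local $h$ such that $H=\sum_v\tau_v(h)$ has exactly one ground state. This ground state is gapped and has density $\nu$.
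\end{theorem}

The construction involves an integer $q$. We set $q=n$ in Theorem \ref{th:1}, and in Theorem \ref{th:2} we take any $q>0$ for which $q\nu$ is an even integer. The next result shows how our models comply with the finite volume theorems.

\begin{theorem}
\label{th:3}
Let $d=2$. On every sufficiently large $M_1\times M_2$ torus with $M_1M_2$ divisible by $q$, these Hamiltonians have a ground state space of dimension $q^2$. The gap above it is bounded below uniformly in $M_1,M_2$.
\end{theorem}

Gapped liquids of singlets have been expected since the proposal of P.W.Anderson \cite{An}. The mechanism is a discrete gauge theory with a background charge \cite{MSF}. It is realized in quantum dimer models \cite{RK,MS}, and the model of \cite{MSP} is exactly solvable and gapped. In these models dimers are independent degrees of freedom. For actual spins, $SU(2)$ invariant models have been given on decorated lattices \cite{RMS}, and parent Hamiltonians of valence bond states in \cite{CF,SPCP}, without a proof of a gap for the latter. We know of no earlier proof of a gapped, translationally invariant, $SU(2)$ invariant ground state with a single spin $1/2$ per unit cell.

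Uniqueness is a separate problem. The abelian gauge theories of A.Kitaev \cite{Ki} have several ground states in the sense of (\ref{gs}), because a static anyon cannot be removed by a local operation \cite{CNN}.

Our proof has three ingredients.
\begin{enumerate}
\item[(1)] Each row of spins is divided into long intervals of fluctuating position, which are recognized by symmetric projections. This is a quantum version of the markers of symbolic dynamics \cite{Kr}.
\item[(2)] A $\Z_q$ Gauss law lets these intervals exchange sites, so that each resulting cluster can form a singlet. The clusters resonate in the manner of \cite{RK}. The Gauss law is solved by independent Markov chains, and so the one-dimensional gap estimate of \cite{FNW} applies.
\item[(3)] Every excitation can be converted locally into light mobile anyons, and a mobile anyon can always lower its energy by spreading. The conversion resembles dissipative state preparation \cite{VWC}. The absence of kink ground states in the XY chain \cite{AM} is a one-dimensional precedent for the last step.
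\end{enumerate}
Our interactions have a large range and are not invariant under lattice rotations. We do not treat irrational densities.

In Section 2 we give a criterion which forces all ground states to satisfy a sequence of local constraints. Sections 3, 4 and 5 construct the terms of the Hamiltonian. The three theorems are proved in Section 6.

\section{Ground States and Local Constraints.}
We write a site as $v=(x,y)$ with $x\in\Z$, $y\in\Z^{d-1}$, and call $\Z\times\{y\}$ the row $y$. An {\it interval} is a finite interval of one row, and we often suppress $y$. A {\it box} is a product of $d$ finite intervals of $\Z$.

Our Hamiltonians have the form
\begin{equation}
H=\sum_{i=1}^4U_i\sum_{v}h^i_v,\qquad h^i_v=\tau_v(h^i_0)\geq0,\qquad U_i\geq U_4=1,
\label{H}
\end{equation}
with $h_0^i$ local (and even for Fermions). We call $i$ the {\it level}. For finite $\Lambda$ set $H^i_\Lambda=\sum_{v\in\Lambda}h^i_v$, and let $P^i_\Lambda$ be the projection onto its kernel, which is a local observable. In a representation on $\HH$, let $\HH_i$ be the common kernel of all terms of level at most $i$, and set $\HH_0=\HH$. For an interval $I$, let $\partial_rI$ be the set of points of $I$ within distance $r$ of an end point.

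For $i=1,2,3$ we will verify the following conditions in every representation, with constants independent of the representation.
\begin{description}
\item[(C1)] There is $\rho$ such that, for $j>i$, the operators $h^j_v$ and $P^i_\Lambda$ commute on $\HH_{i-1}$ whenever the box $\Lambda$ contains all sites within distance $\rho$ of $v$.
\item[(C2)] On $\HH_{i-1}$ the $h^i_v$ are projections, and those of different rows commute. For overlapping intervals $I,J$ we have $\norm{P^i_IP^i_J-P^i_{I\cup J}}\leq\delta(|I\cap J|)$ on $\HH_{i-1}$, where $\delta(m)$ decreases to $0$.
\item[(C3)] For each $\epsilon>0$ there are $r,C$ with the following property. For every sufficiently long interval $I$ there are finitely many local operators $R_j$ which leave $\HH_{i-1}$ invariant, commute there with $h^i_v$ for $v\notin I$, and satisfy, for $\xi\in\HH_{i-1}$,
\begin{equation}
\sum_j\norm{R_j\xi}^2=\norm{\xi}^2,\qquad
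\sum_j(R_j\xi,H^i_IR_j\xi)\leq C(\xi,H^i_{\partial_rI}\xi)+\epsilon\norm{\xi}^2 .
\label{repair}
\end{equation}
\end{description}
Condition (C3) says that an interval can be repaired at a cost which comes only from its ends. By (C1) and induction on $i$, every term of $H$ leaves every $\HH_i$ invariant.

\begin{lmm}
\label{lm:gap}
Under (C1) and (C2) there is $0<\gamma\leq1$ such that $H^i_\Lambda\geq\gamma(1-P^i_\Lambda)$ on $\HH_{i-1}$ for every box $\Lambda$ and $i=1,2,3$.
\end{lmm}
\begin{pf}
We follow \cite{FNW}. Since different rows commute, it suffices to treat $I=[0,\ell]$. Take $m$ larger than the range of the terms, with $\delta=\delta(m)<1/2$. Set $J_k=I\cap[2km,(2k+3)m)$ for $k\geq0$, and $g_k=1-P^i_{J_k}$. Then $g_k$ and $g_l$ commute if $|k-l|\geq2$. Either $J_{k+1}\subset J_k$, or these intervals overlap in $m$ sites. In both cases the inequality for two projections in \cite[Lemma 6.3]{FNW} gives
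$$g_kg_{k+1}+g_{k+1}g_k\geq-\delta(g_k+g_{k+1}).$$
Hence $(\sum g_k)^2\geq(1-2\delta)\sum g_k$, that is, $\sum g_k\geq(1-2\delta)(1-P^i_I)$. Finally $g_k\leq C_mH^i_{J_k}$ by finite dimensionality, and each site lies in at most two $J_k$.
\end{pf}

\begin{rmk}
\label{rm:exact}
{\rm Suppose that the first relation in (\ref{repair}) holds. Suppose also that $R_j\xi$ is always annihilated by $h^i_v$ for $v\in I\setminus\partial_rI$, and is annihilated by $H_I^i$ if $P^i_{\partial_rI}\xi=\xi$. Then the second sum in (\ref{repair}) is at most $|\partial_rI|\,\norm{(1-P^i_{\partial_rI})\xi}^2$. By Lemma \ref{lm:gap} at the two ends, the second relation holds with $\epsilon=0$.}
\end{rmk}

\begin{pro}
\label{pro:constraint}
Assume (C1), (C2) and (C3). The constants $U_3,U_2,U_1$ can be chosen so that the GNS vector of every ground state of $H$ lies in $\HH_3$.
\end{pro}
\begin{pf}
Fix $i\leq3$ and the $U_j$ with $j>i$. Let $\varphi$ be a ground state whose GNS vector $\xi$ lies in $\HH_{i-1}$. We show that $\xi\in\HH_i$ if $U_i$ exceeds a constant which depends neither on $\varphi$ nor on the $U_j$ with $j<i$. The proposition then follows by choosing $U_3,U_2,U_1$ in this order.

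We drop the index $i$ from $P^i$ and set $\eta(\Lambda)=\varphi(H^i_\Lambda)$. Choose $m$ such that $h^i_v$ commutes with $P_I$ when $v$ is farther than $m$ from $I$. Choose $\epsilon$ with $\epsilon(1+2m)\leq\gamma/4$. Take $r$ as in (C3), enlarged so that $r\geq m$ and $\delta(r)\leq\epsilon$. Let $I$ be a long interval, let $J_\pm$ be the intervals of radius $r$ around its end points, and put $J=J_-\cup J_+$ and $Q=1-P_I$. Lemma \ref{lm:gap} gives $\norm{Q\xi}^2\leq\eta(I)/\gamma$.

We sum (\ref{gs}) over $A=R_jQ$. A term $h$ of the Hamiltonian contributes
\begin{equation}
\sum_j(R_jQ\xi,[h,R_j]Q\xi)+(Q\xi,[h,Q]\xi),
\label{contr}
\end{equation}
and we estimate the real parts. Terms of level less than $i$ contribute $0$.

For $v\in I$ we have $h^i_vQ=Qh^i_v=h^i_v$. By (\ref{repair}), these terms together contribute at most $C\eta(J)+\epsilon\eta(I)/\gamma-\eta(I)$.

For $v\notin I$, the contribution of $h^i_v$ is $-(Q\xi,h^i_vP_I\xi)$. It vanishes except for at most $2m$ sites $v$, each of which lies in $J_+$ or $J_-$. For $v\in J_\pm$,
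$$h^i_vP_I\xi=h^i_vP_I(1-P_{J_\pm})\xi+h^i_v(P_IP_{J_\pm}-P_{I\cup J_\pm})(1-P_{I\cup J_\pm})\xi .$$
The norm of this vector is at most $\gamma^{-1/2}(2\eta(J)^{1/2}+\epsilon\eta(I)^{1/2})$. By our choice of $\epsilon$, all terms of level $i$ together contribute at most
$$U_i\big(-\tfrac12\eta(I)+C_1\eta(J)\big),$$
where $C_1$ does not depend on $|I|$. We now fix $I\ni0$ with $|I|/4\geq2C_1|J|+1$.

Only finitely many terms $h$ of higher level fail to commute with $Q$ and the $R_j$. Let $\Lambda\supset I\cup J$ be a box so large that (C1) applies to all of them. Then $QP_\Lambda=0$ and $[h,Q]P_\Lambda\xi=0$. Thus (\ref{contr}) is bounded by a multiple of $\norm{(1-P_\Lambda)\xi}^2\leq\eta(\Lambda)/\gamma$. Since translates of ground states are ground states, we obtain for all $u\in\Z^d$
$$0\leq U_i\big(-\tfrac12\eta(I+u)+C_1\eta(J+u)\big)+C_2\,\eta(\Lambda+u).$$
Take $\kappa>0$ with $e^{\kappa|v|}\leq2$ on $\Lambda$, multiply by $e^{-\kappa|u|}$ and sum over $u$. With $S=\sum_ve^{-\kappa|v|}\varphi(h^i_v)<\infty$, the result is
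$$0\leq(-U_i+2C_2|\Lambda|)S.$$
For $U_i>2C_2|\Lambda|$ we conclude that $S=0$.
\end{pf}

\section{Symmetric Markers.}
We treat two cases together. Fermions are discussed in Remark \ref{rm:fermi}.
\begin{description}
\item[Case A.] The group is $G=U(n)$ and $q=n$. A vector on a finite set of sites is {\it neutral} if it is $SU(n)$ invariant. $F^+_X$ projects onto the symmetric tensors on the set $X$. For a pair $X$, $F^-_X$ projects onto the antisymmetric tensors.
\item[Case B.] The spin is $1/2$, $G=U(1)$, and $q\nu$ is even. A vector on $X$ is {\it neutral} if it has $\nu|X|$ particles. $F^+_X$ is the projection for which all sites of $X$ are empty. For a pair $X$, $F^-_X$ is the projection for which both sites are occupied.
\end{description}
In both cases $F^\pm_X$ are real and $G$ invariant, and $F^+_XF^-_{X'}=0$ if $X'\subset X$. Neutral vectors on equally many sites transform by the same character of $G$. There are at least two orthogonal neutral vectors on $2q$ sites. All vectors used to define the Hamiltonian are chosen real. In Case B, vectors on sets of sites are always chosen in the occupation number basis.

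Fix a large integer $L$ and set $k=\lceil\sqrt L\rceil$, $l=\lceil2L/3\rceil$. A {\it brick} is an interval $[w,w')$ of length $L$ or $L+1$. For a brick $\beta$ starting at $0$, let $B_\beta$ be the product of the following projections.
\begin{enumerate}
\item[(a)] $F^+$ on $\{0,\dots,k\}$.
\item[(b)] $F^-$ on $\{jk,jk+1\}$ for all $j\geq2$ with $jk\leq L/2+k$.
\item[(c)] $F^+$ on $\{l,l+k+1\}$, and $F^-$ on $\{l+t,l+t+k+1\}$ for $1\leq t\leq k$.
\item[(d)] On $\{l+2k+2,l+2k+3\}$, $F^+$ if $|\beta|=L$ and $F^-$ if $|\beta|=L+1$.
\end{enumerate}
For large $L$ these sets are disjoint, lie in $[0,3L/4)$, and contain $O(\sqrt L)$ sites, which we call the {\it marker sites}. For other bricks we define $B_\beta$ by translation.

If $\beta\neq\beta'$ lie in the same row and their starting points differ by $t\leq(L+1)/2$, then
\begin{equation}
B_\beta B_{\beta'}=0 .
\label{orth}
\end{equation}
For $t=0$ this follows from (d), and for $1\leq t\leq k$ from (c). For $t>k$, the set $\{t,\dots,t+k\}$ contains one of the pairs in (b).

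A {\it covering} $\sigma$ of an interval $I$ is a sequence of consecutive bricks, each meeting $I$, whose union contains $I$. We set
$$p_\sigma=\prod_{\beta\in\sigma}B_\beta,\qquad \Pi_I=\sum_{\sigma\ {\rm covering}\ I}p_\sigma .$$

\begin{lmm}
\label{lm:marker}
If $|I|\geq3L$, the $p_\sigma$ of different coverings of $I$ are orthogonal. If $|I\cap J|\geq3L$, then $\Pi_I\Pi_J=\Pi_{I\cup J}$.
\end{lmm}
\begin{pf}
Suppose $p_\sigma p_{\sigma'}\neq0$. Some starting point of $\sigma$ lies between the first and the last starting point of $\sigma'$, hence within $(L+1)/2$ of a starting point of $\sigma'$. By (\ref{orth}) the coverings have a common brick. The starting points of the next bricks on the right are equal, and those of the next bricks on the left differ by at most $1$. These bricks also coincide by (\ref{orth}), and induction gives $\sigma=\sigma'$.

Now let $\sigma$ cover $I$ and $\sigma'$ cover $J$. If they induce different coverings of $I\cap J$, then $p_\sigma p_{\sigma'}=0$. Otherwise $\sigma\cup\sigma'$ covers $I\cup J$ and $p_\sigma p_{\sigma'}=p_{\sigma\cup\sigma'}$.
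\end{pf}

We define
\begin{equation}
h^1_{(x,y)}=1-\Pi_{[x,x+3L]\times\{y\}} .
\end{equation}
Then $P^1_{[s,t]}=\Pi_{[s,t+3L]}$, and (C2) holds for $i=1$ with $\delta=0$.

To verify (C3), let $I=[0,\ell]$. On each of $[10L,13L]$ and $[\ell-13L,\ell-10L]$ we perform the measurement given by the $p_\sigma$ and $1-\Pi$. Let $[w_-,w_+)$ be the interval between the two coverings found. If a measurement gives $1-\Pi$, we use $w_-=13L$ or $w_+=\ell-13L$ instead. Every interval of length at least $L^2$ can be tiled by bricks. We choose a tiling $\sigma$ of $[w_-,w_+)$ and {\it reset} these sites to a unit vector $\chi$ in the range of $p_\sigma$. This means that we apply the operators $\ket{\chi}\langle\chi_j|$, where $\chi_j$ runs through an orthonormal basis.

Let the $R_j$ be the resulting products, and let $r=20L$. They are supported away from the terms with $v\notin I$, and their ranges are annihilated by the terms in $I\setminus\partial_rI$. If $P^1_{\partial_rI}\xi=\xi$, both measurements succeed. The measured vector is then a sum over extensions of the two coverings out to $0$ and to $\ell+3L$. The reset does not touch these bricks and joins them to a covering of $[0,\ell+3L]$. Hence Remark \ref{rm:exact} gives (C3) for $i=1$.

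By a covering of a box we mean a covering of each of its rows, and $p_\sigma$ is the corresponding product. If $\Lambda$ is a much larger box, then $p_\sigma P^1_\Lambda$ is the sum of $p_\tau$ over the extensions $\tau$ of $\sigma$. Thus the $p_\sigma$ commute on $\HH_1$, and the positions of the bricks are classical observables there.

Moreover, let $\sigma,\sigma'$ be coverings of a box whose bricks have the same union, and let $A$ be supported in this union. The operator
\begin{equation}
p_{\sigma'}Ap_\sigma
\label{adm}
\end{equation}
maps the range of $p_\tau$ into that of $p_{\tau'}$, where $\tau'$ is $\tau$ with $\sigma$ replaced by $\sigma'$. Its adjoint has the same form, so it commutes with $P^1_\Lambda$ for large $\Lambda$. All operators below are sums of products of operators (\ref{adm}). They therefore leave $\HH_1$ invariant, and (C1) holds for $i=1$.

\section{Neutral Clusters and the Gauss Law.}
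Set $y^\pm=y\pm(1,0,\dots,0)$. This is where we need $d\geq2$. When counting sites, we identify $\Z_q$ with $\{0,\dots,q-1\}$.

\begin{df}
A configuration consists of the following data.
\begin{enumerate}
\item[(i)] A tiling of each row $y$ by bricks. Their starting points are called walls and form the set $W_y$.
\item[(ii)] A set of sites called defects, any two of which in the same row have distance greater than $L$. Each defect carries two values $a,b\in\Z_q$.
\item[(iii)] A function $e:\Z^d\to\Z_q$ which satisfies the Gauss law
\begin{equation}
e(x+1,y)-e(x,y)=1+1_{W_y}(x)-1_{W_{y^-}}(x)-a(x,y),
\label{gauss}
\end{equation}
where $a(x,y)=0$ if there is no defect at $(x,y)$.
\end{enumerate}
\end{df}
The value $a$ is the electric charge of a defect. The value $b$ will allow it to carry magnetic flux.

A brick $\beta=[w,w')\times\{y\}$ contains at most one defect. The {\it label} of $\beta$ consists of $e(w,y)$ together with the relative position and the values of its defect, if there is one. There are $O(L)$ labels. The label and the walls determine $e(w',y)$. We call the labels of two consecutive bricks {\it compatible} if they give the same $e$ at the common wall and respect the distance condition in (ii).

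We now represent configurations by product vectors. In $[w+3L/4,w+L)$ we fix, relative to $w$, four disjoint sets: a {\it register} of $2qk$ sites, two {\it loan sites}, $q$ {\it carry sites} and $q$ {\it defect sites}. The register has at least $2^k$ orthonormal neutral vectors. We assign a different one to each label.

The brick starting at $(w,y)$ borrows one loan site from the brick containing $(w,y^+)$. A brick receives at most two such requests, and it serves them from left to right. The {\it cell} of a brick is the brick with the borrowed site added and the lent sites removed. The cells partition $\Z^d$ and depend only on the walls.

If $\beta$ has a defect of charge $a$, its first $a$ defect sites form the {\it core}. The core will carry an arbitrary vector in the range of $F^+$ (this space is $\C$ if $a=0$). The {\it body} of $\beta$ is obtained from its cell by removing the register, the core and the first $e(w',y)$ carry sites, and by adding the first $e(w,y)$ carry sites of the preceding brick. Modulo $q$, the size of the body is
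$$(w'-w)+1-|W_{y^-}\cap[w,w')|-a-e(w',y)+e(w,y).$$
This is $0$, as we see by summing (\ref{gauss}) over $\beta$.

For large $L$ the body has a neutral unit vector in the range of $B_\beta$. Indeed, it has $L-O(\sqrt L)$ sites, among them all $O(\sqrt L)$ marker sites. In Case B we fill the other sites so as to reach density $\nu$. In Case A we divide the body into sets of $n$ sites, each with at most one marker site, and take the product of their singlets. The restriction of this vector to the marker sites is the tracial state. So its image under $B_\beta$ is not zero, and we normalize it. We fix one such {\it body vector} for each pair of a brick and a body, up to translation.

In this way a configuration partitions $\Z^d$ into registers, bodies and cores. We call these sets {\it pieces}. Every piece other than a core carries a prescribed neutral vector.

Given the walls near a brick $\beta$, let $\Gamma_\beta$ be the projection which expresses the following requirements. The registers of $\beta$ and of the next brick hold compatible labels. The body determined by the label of $\beta$ is in its body vector, and the core is in the range of $F^+$. This projection commutes with the $B_{\beta'}$ of the given bricks. We define
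\begin{equation}
h^2_v=\sum_\sigma p_\sigma(1-\Gamma_\beta),
\end{equation}
where $\sigma$ runs over those coverings of a fixed large box around $v$ which have a brick $\beta$ starting at $v$.

\begin{lmm}
(C2) and (C3) hold for $i=2$.
\end{lmm}
\begin{pf}
We may fix the walls in a large box. The $\Gamma_\beta$ of different rows act on different cells. Within a row we may also fix the contents of the registers. Then $\Gamma_\beta$ acts only on the cells of $\beta$ and of the preceding brick. For consecutive bricks, either one of the projections is zero, or the labels are compatible and the bodies and cores are disjoint. So all $h^2_v$ commute on $\HH_1$, and (C2) follows.

For $I=[0,\ell]$, let $\beta_-$ and $\beta_+$ be the bricks containing $10L$ and $\ell-10L$. We measure their registers. If a register holds no label, we proceed as if it held some fixed label. For the bricks strictly between $\beta_-$ and $\beta_+$ we choose labels with a single defect, placed in the middle of $I$. By (\ref{gauss}), its charge can be chosen so that all labels from $\beta_-$ to $\beta_+$ are compatible. We reset the pieces of these intermediate bricks to the prescribed vectors, with a fixed vector on the core. For the reset we use a basis of the range of the product of their $B_\beta$.

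These operations preserve the walls and touch no cell of another row. Afterwards all terms in $I\setminus\partial_{20L}I$ vanish. If the terms in $\partial_{20L}I$ vanished before, the bodies and cores of $\beta_\pm$ were correct and are not touched, so all terms in $I$ vanish afterwards. Remark \ref{rm:exact} applies.
\end{pf}

Next we describe the operators which change configurations. The {\it pattern} $c$ of a configuration in a box $\Lambda$ consists of the labels of the bricks meeting $\Lambda$, together with the covering of the box obtained by enlarging $\Lambda$ by $3L$ on all sides. Let $p(c)$ be the product of $p_\sigma$ for this covering with the projections prescribed on the pieces of the bricks meeting $\Lambda$. Different patterns in $\Lambda$ give orthogonal projections, and $\sum_cp(c)=1$ on $\HH_2$.

By {\it row data} we mean the walls, the defects with their values, and the core vectors in one row $y$. Consider a matrix unit which replaces given row data on an interval by other row data. We assume that the walls and defects within $2L$ of the ends stay the same, and that
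\begin{equation}
\mbox{the number of walls and the sum of the charges are unchanged modulo } q .
\label{cons}
\end{equation}
By (\ref{cons}) there is a unique finitely supported change of $e$ which maintains (\ref{gauss}). It takes place in the rows $y$ and $y^+$. Let $c$ and $c'$ be the patterns before and after the change in a large box. The pieces which change, together with the cores in the interval, cover the same finite set $Y$ before and after, because the remaining pieces are identical. Let $\ket{c}_Y$ and $\ket{c'}_Y$ be the two product vectors on $Y$. We represent the matrix unit by the local operator
\begin{equation}
\sum_cp(c')\,\big(\ket{c'}\langle c|\big)_Y\,p(c),
\label{unit}
\end{equation}
where $c$ runs over the patterns which contain the given row data.

We call linear combinations of such matrix units {\it row operators}. Their representatives have the following properties.
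\begin{enumerate}
\item[(R1)] On $\HH_2$ they multiply as the row operators do, and those of different rows commute. Indeed, they replace one product vector by another with coefficient $1$, and the change of $e$ is determined by the total change of the row data.
\item[(R2)] For large boxes $\Lambda$ they commute with $P^2_\Lambda$ on $\HH_1$. Indeed, (\ref{unit}) and its adjoint replace correct pieces by correct pieces and leave the others alone.
\item[(R3)] If a row operator has real coefficients and carries the core vectors unchanged from the old cores to the new ones, its representative is real and $G$ invariant. Indeed, the neutral pieces in $Y$ then cover the same number of sites before and after.
\end{enumerate}
The terms of levels 3 and 4 will be built from such operators, so (R2) gives (C1) for $i=2$.

\begin{rmk}
\label{rm:fermi}
{\rm For spinless Fermions we use Case B. All projections defined so far are functions of occupation numbers. To each piece we associate the product of the creation operators of its occupied sites, in lexicographic order. These monomials are even, since $q\nu$ is even and the cores are empty. Hence the monomials of disjoint pieces commute. Let $M_c$ be their product over the pieces in $Y$, and read $(\ket{c'}\langle c|)_Y$ as $M_{c'}F^+_YM_c^*$. No signs arise, and (R1), (R2), (R3) remain true.

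The resets of levels 1 and 2 become monomials which may be odd. This is allowed in (\ref{gs}). We use only their ranges, the first relation in (\ref{repair}), and their commutation with even operators. So all our proofs apply to Fermions.}
\end{rmk}

\section{Resonance and Mobile Defects.}
We work in one row, on $\HH_2$. Set $u(x)=x-\max\{w\in W:w<x\}$, and choose $N:\Z\to\Z_q$ with
$$N(x+1)-N(x)=1_W(x).$$
The function $N$ is unique up to a constant. Then $z=(u,N)$ is a path in the directed graph with vertex set $\{1,\dots,L+1\}\times\Z_q$ and edges
$$(u,N)\to(u+1,N)\quad(u\leq L),\qquad (u,N)\to(1,N+1)\quad(u\geq L).$$
This graph is strongly connected and has closed paths of lengths $qL$ and $qL+1$. By the Perron-Frobenius theorem, its adjacency matrix $\mathsf A$ satisfies
\begin{equation}
\mathsf A^m(\theta,\theta')=\lambda^m\,\mathsf r(\theta)\,\mathsf l(\theta')\,(1+o(1))\qquad(m\to\infty),
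\label{PF}
\end{equation}
with $\mathsf r,\mathsf l>0$ and $\sum_\theta\mathsf r(\theta)\mathsf l(\theta)=1$.

A {\it retiling} of $[s,t]$ replaces the path on $[s,t]$ by another path with the same end points. Each defect keeps its position $x$, its charge, its core vector and the difference $b-N(x)$. This rule does not depend on the constant in $N$, and it satisfies (\ref{cons}). Let $E_{[s,t]}$ be the average over all retilings of $[s,t]$. It is a row operator and an orthogonal projection.

Let $s\leq s'<t\leq t'$, and give the uniform measure to the paths on $[s,t']$ with fixed end points. Then $E_{[s,t]}$ and $E_{[s',t']}$ are the conditional expectations given the path on $[t,t']$ and on $[s,s']$, respectively. The joint law of these two parts is proportional to $\mathsf A^{t-s'}(z(s'),z(t))$. By (\ref{PF}) it has density $1+o(1)$ with respect to the product of its marginals. Therefore, uniformly in $s$ and $t'$,
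\begin{equation}
\norm{E_{[s,t]}E_{[s',t']}-E_{[s,t']}}\to0\qquad(t-s'\to\infty).
\label{mix}
\end{equation}
Fix $m_0$ such that this norm is less than $1$ whenever $t-s'\geq m_0-1$.

Let $D_x$ be the projection for which there is a defect at $x$. Let $T_x$ move a defect from $x+1$ to $x$, keeping its charge, its core vector and $b-N$. We let $T_x$ act as zero if there is no defect at $x+1$ or if the move would violate the distance condition. We define
\begin{equation}
h^3_x=|1-E_{[x,x+m_0]}|^2,\qquad h^4_x=|D_x|^2+|D_x-T_x|^2 .
\end{equation}
Here $|X|^2$ means $\hat X^*\hat X$, where $\hat X$ is a representative (\ref{unit}) of the row operator $X$. We choose the representatives at the origin and translate them. This completes the definition of the terms in (\ref{H}). All of them are local, positive, real and $G$ invariant.

\begin{lmm}
(C1), (C2) and (C3) hold for $i=3$.
\end{lmm}
\begin{pf}
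The operators $D_x$ and $T_x$ commute with retilings, which gives (C1). By the choice of $m_0$ and induction, $P^3_{[s,t]}=E_{[s,t+m_0]}$ on $\HH_2$. So (C2) follows from (\ref{mix}) and (R1).

We turn to (C3), with $I=[0,\ell]$. The repair has two steps. First we measure the position of the leftmost defect within distance $L$ of $\lfloor\ell/2\rfloor$. If there is none, we create one at $\lfloor\ell/2\rfloor$, with $a=0$ and with $b$ in the uniform superposition. These row operators commute with retilings.

After this step we have a distinguished defect, say at $x_*$, and we fix the constant in $N$ by $N(x_*)=b$. The row data now consist of the path $z$ and, independently of it, the positions, charges and core vectors of the defects and the differences $b-N$ of the other defects. Retilings act on $z$ alone. Any operator on the paths on an interval which preserves their end points is now a row operator.

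For long $[s,t]$, let $\ket{\theta,\theta'}_{s,t}$ be the normalized sum of the paths from $\theta$ to $\theta'$. We write concatenation as a product. By (\ref{PF}), when both $t-s$ and $t'-t$ are large,
\begin{equation}
\ket{\theta,\theta'}_{s,t'}=\sum_\zeta\big(\sqrt{\mathsf r(\zeta)\mathsf l(\zeta)}+o(1)\big)\,\ket{\theta,\zeta}_{s,t}\,\ket{\zeta,\theta'}_{t,t'} .
\label{cut}
\end{equation}
Take $s\geq m_0$ large, $r=2s$ and $\ell\gg s$. In the second step, for each path $j$ on $[2s,\ell-2s]$ with end points $j_-,j_+$, we use the partial isometry
$$\ket{\theta,j_-}_{s,2s}\,\ket{j}\,\ket{j_+,\theta'}_{\ell-2s,\ell-s}\ \longmapsto\ \ket{\theta,\theta'}_{s,\ell-s}\qquad\mbox{for all }\theta,\theta' .$$
We add the operators $\ket{\theta,\theta'}_{s,\ell-s}\langle\chi|$, where $\chi$ runs through an orthonormal basis of the vectors with end points $\theta,\theta'$ which are orthogonal to all vectors on the left. Let the $R_j$ be the products of the operators of the two steps. They satisfy the first relation in (\ref{repair}).

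A term $h^3_x$ with $[x,x+m_0]\subset[s,\ell-s]$ annihilates every $R_j\xi$. A term with $x+m_0\leq s$ or $x\geq\ell-s$ commutes with the $R_j$, and if it lies in $I$, it lies in $\partial_rI$. The terms of other rows commute with the $R_j$ by (R1). At most $2m_0$ terms remain, and each is bounded by $1-E_{[0,\ell]}$.

Suppose that $P^3_{\partial_rI}\xi=\xi$. The first step preserves this property, so afterwards the path factor is spanned by the vectors
$$\ket{\theta,j_-}_{0,2s}\,\ket{j}\,\ket{j_+,\theta'}_{\ell-2s,\ell}.$$
By (\ref{cut}) at the points $s$ and $\ell-s$, the second step sends such a vector to $\ket{\theta,\theta'}_{0,\ell}+o(1)$ as $s\to\infty$, uniformly in $\ell$. Different $j$ belong to different operators, and different $(\theta,\theta')$ remain orthogonal. For general $\xi\in\HH_2$ it follows that
$$\sum_j\norm{(1-E_{[0,\ell]})R_j\xi}^2\leq2\norm{(1-P^3_{\partial_rI})\xi}^2+o(1)\norm{\xi}^2 .$$
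Together with Lemma \ref{lm:gap}, this proves (\ref{repair}) for large $s$.
\end{pf}

We now fix $U_3,U_2,U_1$ as in Proposition \ref{pro:constraint}.

\begin{pro}
\label{pro:zero}
Every ground state $\varphi$ of $H$ satisfies $\varphi(h^i_v)=0$ for all $i$ and $v$.
\end{pro}
\begin{pf}
The GNS vector $\xi$ lies in $\HH_3$, so it remains to show that there are no defects. Fix a row and a large $M$. Let $Q$ be the projection for which $[-M,M]$ contains a defect. On its range we fix $N$ by requiring $N=b$ at the leftmost defect in $[-M,M]$.

Let $j$ specify the positions and charges of the defects in $[-M,M]$, basis vectors for their cores, and the differences $b-N$. Let $g$ be the normalized indicator function of $[-M/2,M/2]$. We define a row operator $K_j$ as follows. It projects on $j$, removes these defects, and inserts a single defect at $x$ with amplitude $g(x)$. The new defect has the total charge of the old ones, a fixed core vector, and $b=N(x)$. Then $\sum_jK_j^*K_j=Q$. The $K_j$ commute with retilings, so they leave $\HH_3$ invariant.

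We sum (\ref{gs}) over $A=K_j$. Only terms of level 4 in this row contribute, and we get
$$\sum_{|x|\leq M+2L}\Big(\sum_j(K_j\xi,h^4_xK_j\xi)-(Q\xi,h^4_x\xi)\Big)\geq0 .$$
For $|x|<M$ we have $Qh^4_x=h^4_x$. The first part of the sum over these $x$ equals
$$\Big(1+\sum_x|g(x)-g(x+1)|^2\Big)\varphi(Q)=(1+O(M^{-1}))\,\varphi(Q).$$
For the other $x$ we use $h^4_x\leq3(D_x+D_{x+1})$ and the fact that $K_j$ creates no defect there. Each of these summands is at most $C\varphi(D_x+D_{x+1})^{1/2}$ in absolute value. Hence
\begin{equation}
\sum_{|x|<M}\varphi(h^4_x)\leq(1+O(M^{-1}))\,\varphi(Q)+C\sum_{M\leq|x|\leq M+2L}\varphi(D_x+D_{x+1})^{1/2}.
\label{spread}
\end{equation}
The right side is bounded in $M$, and $h^4_x\geq D_x$. So $\sum_x\varphi(D_x)<\infty$, and the last sum in (\ref{spread}) tends to $0$. Since $\varphi(Q)\leq\sum_x\varphi(D_x)$, we obtain
$$\sum_x\varphi(h^4_x)\leq\sum_x\varphi(D_x).$$
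By the definition of $h^4_x$, this forces $D_x\xi=T_x\xi$ for every $x$. As $T_x^*T_x\leq D_{x+1}$, we have $\varphi(D_x)\leq\varphi(D_{x+1})$. A nonnegative, nondecreasing, summable sequence vanishes. Thus $\varphi(D_x)=0$ and $\varphi(h^4_x)=0$.
\end{pf}

\section{Uniqueness and Spectral Gap.}
\begin{pro}
\label{pro:unique}
There is exactly one state $\omega$ with $\omega(h^i_v)=0$ for all $i$ and $v$.
\end{pro}
\begin{pf}
Take a configuration without defects, and sum the product vectors obtained from it by retiling the rows of a large box. This sum is annihilated by all terms well inside the box. A weak$*$ limit of the corresponding states proves existence.

Let $\varphi$ be any state annihilating all terms, with GNS vector $\xi$. It has no defects. We first show that the numbers $\varphi(p(c))$ determine $\varphi$. Let $A$ be local, and consider patterns without defects in a much larger box. We have
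$$\varphi(A)=\sum_{c,c'}(\xi,p(c')Ap(c)\xi).$$
If $p(c')Ap(c)\neq0$, the walls of $c$ and $c'$ agree outside a fixed neighbourhood of the support of $A$. This follows from Lemma \ref{lm:marker} for intervals away from that support. By orthogonality of the register vectors, the labels also agree there.

Let $\Delta_y$ be the difference of the numbers of walls of $c'$ and $c$ in the row $y$. Summing (\ref{gauss}) along the row gives $\Delta_y\equiv\Delta_{y^-}$ modulo $q$. Since $\Delta_y=0$ for distant rows, $\Delta_y\equiv0$ for all $y$. So $c'$ is obtained from $c$ by retilings.

All pieces near the support of $A$ carry prescribed vectors. Hence $p(c')Ap(c)$ is a number $\kappa(c',c)$, independent of $\varphi$, times the partial isometry which retiles $c$ into $c'$. Since $\xi$ is fixed by all $E_{[s,t]}$, this partial isometry maps $p(c)\xi$ to $p(c')\xi$. Therefore
$$\varphi(A)=\sum_{c,c'}\kappa(c',c)\,\varphi(p(c')).$$
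We also see that the $\varphi(p(c))$ define a probability measure $\mu$ on configurations without defects which is invariant under retilings.

It remains to show that $\mu$ is unique. Fix finitely many rows, and condition on the class of the configuration modulo retilings of $[-M,M]$ in these rows. Normalize $N_y(-M)=0$. The paths $z_y$ on $[-M,M]$ are then independent, and uniformly distributed with given end points. If both $y$ and $y^-$ are among our rows, (\ref{gauss}) gives
$$e(x,y)=t_y+x+N_y(x)-N_{y^-}(x),$$
where $t_y$ depends only on the class.

Let $M\to\infty$. By (\ref{PF}), the law of $z_y$ on a fixed interval converges, uniformly in the end points, to a limit which does not depend on them. This limit is invariant under $N\to N+1$, since that map is an automorphism of the graph. So we can absorb the $t_y$ successively into the $N_y$, and the limiting law of $(W,e)$ does not depend on the class. Thus every local marginal of $\mu$ is determined.
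\end{pf}

\begin{pf}[Proof of Theorem \ref{th:1} and Theorem \ref{th:2}]
Set $h=\sum_iU_ih^i_0$, and let $\Omega$ be the GNS vector of $\omega$. Since every term annihilates $\Omega$,
\begin{equation}
\omega(A^*[H,A])=\sum_{i,v}U_i\,(A\Omega,h^i_vA\Omega)\geq0 .
\label{form}
\end{equation}
So $\omega$ is a ground state. By Propositions \ref{pro:zero} and \ref{pro:unique} it is the only one. The states which vanish on all $h^i_v$ form a face of the state space, so $\omega$ is pure. In its GNS representation every unit vector of $\HH_4$ defines the state $\omega$. By irreducibility, $\HH_4=\C\Omega$.

Let $\psi=A\Omega$, and let $\psi_i$ be its component in $\HH_{i-1}\ominus\HH_i$. Every term is positive and leaves these subspaces invariant. Hence
$$\sum_v(\psi,h^i_v\psi)\geq\sum_v(\psi_i,h^i_v\psi_i)\geq\gamma\norm{\psi_i}^2 .$$
For $i\leq3$ the last inequality is Lemma \ref{lm:gap} with $\Lambda\uparrow\Z^d$. For $i=4$ it holds because, on $\HH_3$, the $D_v\leq h^4_v$ are commuting projections with common kernel $\HH_4$. We have $U_i\geq1$ and $\sum_i\norm{\psi_i}^2=\omega(A^*A)-|\omega(A)|^2$. Thus (\ref{form}) gives (\ref{gap}).

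In Case A, $h$ is real and $U(n)$ invariant. By Schur-Weyl duality it is a real linear combination of permutations. This proves Theorem \ref{th:1}.

In Case B, including Fermions, $h$ is $U(1)$ invariant. Every piece of a configuration without defects has density $\nu$, so the particle number in a box $\Lambda$ differs from $\nu|\Lambda|$ by at most a constant times the surface of $\Lambda$. By uniqueness $\omega$ is translationally invariant, and so its density is $\nu$. This proves Theorem \ref{th:2}.
\end{pf}

\begin{pf}[Proof of Theorem \ref{th:3}]
On the torus the rows are rings. The proof of Lemma \ref{lm:marker}, for two arcs which overlap at both ends, shows that $\HH_1$ is the orthogonal sum of the ranges of $p_\sigma$ over all tilings of the rings. Then $\HH_2$ is spanned by the product vectors of the configurations on the torus, and every term leaves every $\HH_i$ invariant as before. The proof of Lemma \ref{lm:gap} applies to a whole ring, with the intervals $J_k$ arranged cyclically. The preceding proof now gives $H\geq\gamma'$ on $\HH_4^\perp$, with $\gamma'>0$ independent of the torus.

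The dimension of $\HH_4$ is the number of classes of configurations without defects modulo retilings. Let $k_y$ be the number of walls in the row $y$, modulo $q$. The Gauss law is solvable exactly when $M_1+k_y-k_{y-1}\equiv0$ for all $y$. As $q$ divides $M_1M_2$, there are $q$ such sequences $(k_y)$, and each occurs when $M_1$ is large. Given the walls, the values $e(0,y)$ are arbitrary and determine $e$. Retilings preserve $(k_y)$ and $\sum_ye(0,y)$, so there are at least $q^2$ classes.

There are no other invariants. The walls of the row $y$ give a path with $z(x+M_1)=z(x)+(0,k_y)$. By (\ref{PF}), we can retile a long arc so that this path agrees on half of the ring with any other such path. Retiling the other half then makes the two paths equal. So we can reach any walls with the same $k_y$. We can also replace $N_y$ by $N_y+1$, which adds $1$ to $e(\cdot,y)$ and subtracts $1$ from $e(\cdot,y+1)$. Hence there are exactly $q^2$ classes.
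\end{pf}

\end{document}
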